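# The Calderón problem for $W^{1,2}$ conductivities: reconstruction, and logarithmic stability in $W^{1,p}$ for $p>2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$, we reconstruct a uniformly elliptic conductivity in $W^{1,2}$ on a Lipschitz domain from its Dirichlet-to-Neumann map. We also prove logarithmic stability under an a priori bound in $W^{1,p}$, for any $p>2$. There is no smallness assumption and no condition near the boundary.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a bounded Lipschitz domain. A *conductivity* is a positive function $\gamma$ with $\gamma,1/\gamma\in L^\infty(\Omega)$. Its Dirichlet-to-Neumann map $\Lambda_\gamma:H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)$ is defined by
$$\langle\Lambda_\gamma u,u'\rangle=\int_\Omega\gamma\nabla u\cdot\nabla u',\qquad u,u'\in H^1(\Omega),\quad\nabla\cdot\gamma\nabla u=0 .$$
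Calderón [4] asked whether $\gamma$ can be computed from $\Lambda_\gamma$.

### Previous results

*Reconstruction.* The first procedures are due to Nachman [14] and Novikov [15]. García and Zhang [10] treated $C^1$ conductivities. Tarikere [20] treated conductivities in $H^{3/2,2n}$ that equal $1$ near the boundary. Caro, García-Ferrero and Rogers [6] treated all Lipschitz conductivities.

*Stability.* Alessandrini [1] proved a logarithmic estimate, which is optimal up to the exponent by Mandache [13]. The weakest a priori bound known to me is $C^{1,\epsilon}$, due to Caro, García and Reyes [5]. The estimate in [20] assumes a bound in $H^{2-s,n/s}$, $0<s<1/2$.

*Uniqueness.* After Sylvester–Uhlmann [19] and Haberman–Tataru [12], Caro and Rogers [7] proved uniqueness for Lipschitz conductivities. Uniqueness in $W^{1,n}$ is due to Haberman [11] for $n=3,4$, and to Chen, Jiang, Liu and Tao [8] for all $n\ge4$. The preprint [16] announces that uniqueness fails for bounded measurable conductivities when $n=3$.

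The texts of two related December 2026 preprints, arXiv:2612.10207 and arXiv:2612.17170, were not available to me. This comparison does not take them into account.

### New results

**Theorem 1.** *Every conductivity $\gamma\in W^{1,2}(\Omega)$ is recovered from $\Lambda_\gamma$ by the procedure of Section 2. In particular, $\gamma\mapsto\Lambda_\gamma$ is injective on this class.*

**Theorem 2.** *Let $p>2$, and let $\gamma_1,\gamma_2$ satisfy $K^{-1}\le\gamma_j\le K$ and $\|\gamma_j\|_{W^{1,p}(\Omega)}\le K$. If $\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|_{H^{1/2}\to H^{-1/2}}\le\delta$ with $0<\delta\le1/2$, then*
$$\|\gamma_1-\gamma_2\|_{L^2(\Omega)}\le C|\log\delta|^{-\sigma},$$
*where $\sigma=\sigma(n,p)>0$ and $C=C(\Omega,p,K)$. If $p>n$ and $0\le\alpha<1-n/p$, the same holds in $C^\alpha(\overline\Omega)$, with $C$ and $\sigma$ depending also on $\alpha$.*

These theorems contain both parts of [20, Theorem 1.1] and enlarge the classes of [5] and [6]. Theorem 1 also lowers the uniqueness exponent of [8, 11] from $n$ to $2$. Both theorems allow discontinuous conductivities such as $2+x_1/|x|$. I do not decide whether the exponent $2$ is optimal, or whether Theorem 2 holds at $p=2$.

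### Method and credit

We use the central idea of [8]. One superposes complex exponentials with a common real part of size $T$, discards $o(T^{n-2})$ dimensions, and takes traces averaged over directions. The boundary integral equation is Nachman's. The weights, their localization and the use of averaging go back to [12]. Smoothing the conductivity at a scale depending on $T$ appears in [17].

There are three further ingredients.

1. Only the frequencies of $\log\gamma$ below $T$ are converted into a potential. The rest stays in divergence form and is inverted by ellipticity. This removes the need for $\nabla\gamma\in L^n$.
2. The discarded dimensions depend on the unknown $\gamma$. We suppress them, using only the data, by truncating the singular values of the scattering operator.
3. The second Born term does not decay uniformly on bounded subsets of $W^{1,p}$. We show that its average behaves like an $L^1$ function. This gives extra smoothness for $\log\gamma_1-\log\gamma_2$ at moderate frequencies, which yields stability.

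**Notation.** We write $\hat u(k)=\int e^{-ik\cdot x}u\,dx$, $\langle k\rangle=1+|k|$ and $B_r=B(0,r)$. The pairing $\langle\cdot,\cdot\rangle$ is bilinear and $(\cdot,\cdot)$ is sesquilinear. Lebesgue norms are $\|\cdot\|_r$. The operator, Hilbert–Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_{HS}$ and $\|\cdot\|_{tr}$. Fix an even $0\le\Phi\in C_c^\infty(B_1)$ of integral one, and let $u_\lambda=\lambda^n\Phi(\lambda\,\cdot)*u$ denote mollification.

## 2. The reconstruction procedure

### Step 1. Pass to a ball

The following boundary determination is known [2, 3, 18]. We include a short proof.

**Lemma 2.1.** *Let $\gamma\in W^{1,2}(\Omega)$ be a conductivity. For $y\in\partial\Omega$, let $y^t$ be the point at distance $t$ from $y$ on the axis of an exterior cone, and put $u^t=|x-y^t|^{2-n}$. For almost every $y$, the trace of $\gamma$ is*
$$\gamma(y)=\lim_{t\to0}\ \langle\Lambda_\gamma u^t,u^t\rangle\Big/\int_\Omega|\nabla u^t|^2 .$$
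*Consequently $\|\gamma_1-\gamma_2\|_{L^\infty(\partial\Omega)}\le C_\Omega\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|$.*

*Proof.* For almost every $y$ we have $\int_{\Omega\cap B(y,r)}|\gamma-\gamma(y)|=o(r^n)$, by [9, §5.3]. In $\Omega$ we have $|\nabla u^t|^2\asymp(t+|x-y|)^{2-2n}$. Summing over dyadic annuli gives
$$\int_\Omega|\nabla u^t|^2\asymp t^{2-n},\qquad\int_\Omega|\gamma-\gamma(y)|\,|\nabla u^t|^2=o(t^{2-n}).$$
Since $u^t$ is harmonic, $\int\nabla u\cdot\nabla u^t=\int|\nabla u^t|^2$ for every $u$ with the same trace. Cauchy–Schwarz and Dirichlet's principle therefore give
$$\frac{\big(\int_\Omega|\nabla u^t|^2\big)^2}{\int_\Omega\gamma^{-1}|\nabla u^t|^2}\le\langle\Lambda_\gamma u^t,u^t\rangle\le\int_\Omega\gamma|\nabla u^t|^2 .$$
This proves the formula. For the last claim, subtract its mean from $u^t$ and use the trace and Poincaré inequalities. ∎

After a dilation, $\overline\Omega\subset B_1$. Put $\ell=\frac12\log\gamma$. Extend its now known trace harmonically to $B_1\setminus\overline\Omega$, with value $0$ on $\partial B_1$, and then by zero. We obtain $\gamma=e^{2\ell}$ on $\mathbb R^n$, known outside $\Omega$, with
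$$\operatorname{supp}\ell\subset\overline{B_1},\qquad\|\ell\|_\infty+\|\nabla\ell\|_2\le K_0\tag{2.1}$$
for some $K_0$. Let $B=B_3$. By Dirichlet's principle, the Dirichlet-to-Neumann map of $B$ is given on real data $u^0$ by
$$\langle\Lambda^B_\gamma u^0,u^0\rangle=\min_{u\in H^1(B),\ u|_{\partial B}=u^0}\Big(\int_{B\setminus\Omega}\gamma|\nabla u|^2+\langle\Lambda_\gamma u|_{\partial\Omega},u|_{\partial\Omega}\rangle\Big).\tag{2.2}$$
So $\Lambda^B_\gamma$ is known. Through Section 7 we assume only (2.1). Constants $C$ depend only on $n$, $K_0$ and fixed auxiliary functions.

### Step 2. Solve Nachman's equation

Let $T\ge100$ and $N=T^{n-2}$. For $\rho\in\mathbb R^n$ with $\tau=|\rho|\in[T,2T]$, the operator $P=e^{-\rho\cdot x}(-\Delta)e^{\rho\cdot x}$ has symbol
$$m(\xi)=m_\rho(\xi)=|\xi|^2-\tau^2-2i\rho\cdot\xi .$$
Its zero set is $\Sigma=\{\xi\perp\rho:|\xi|=\tau\}$. The function $1/m$ is locally integrable, by (3.1) below, and is $O(|\xi|^{-2})$ at infinity. Thus Faddeev's operator $G=m(D)^{-1}$ maps $H^{-1}_{\rm comp}$ to $H^1_{\rm loc}$, and $PG=I$.

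Let $\nu$ be the uniform measure on $\Sigma$ of total mass $N$. Put $\mathcal H=L^2(\nu)$ and
$$Ea(x)=\int e^{i\xi\cdot x}a(\xi)\,d\nu(\xi).$$
For a compactly supported distribution $u$, we have $E^*u=\hat u|_\Sigma$. The operator $\mathcal T(u)=E^*uE$ on $\mathcal H$ has kernel $\hat u(\eta-\xi)$.

Define a distribution $\Gamma v$, supported on $\partial B$ and depending only on $v|_{\partial B}$, by
$$\langle\Gamma v,v'\rangle=\langle(\Lambda^B_\gamma-\Lambda^B_1)(e^{\rho\cdot x}v),\,e^{-\rho\cdot x}v'\rangle .$$
Nachman's equation in $H^{1/2}(\partial B)$ is
$$\mathcal Kv:=v+(G\Gamma v)|_{\partial B}=Ea|_{\partial B}.\tag{2.3}$$
The operator $\mathcal K$ is Fredholm (Lemma 4.1), but we do not claim that it is invertible. Let $\mathcal K^\dagger=\lim_{t\downarrow0}(\mathcal K^*\mathcal K+t)^{-1}\mathcal K^*$ be its Moore–Penrose inverse. The *scattering operator* is the compact operator on $\mathcal H$ given by
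$$S_\rho a=E^*\Gamma\mathcal K^\dagger(Ea|_{\partial B}).$$

### Step 3. Truncate and average

Let $S^{[M]}$ be obtained from $S$ by lowering to $M$ every singular value that exceeds $M$.

Fix a probability density $\psi\in C_c^\infty(1,2)$. Let $\mathbb E$ denote the average over $\rho=Tt\omega$, where $t$ has density $\psi$ and $\omega$ is independent and uniform on $\mathbb S^{n-1}$. We identify the spaces $\mathcal H$ by dilation and a measurable choice of rotations. Put
$$c_n=\frac{|\mathbb S^{n-3}|}{|\mathbb S^{n-2}||\mathbb S^{n-1}|},\qquad\beta_0=c_n\int\psi(t)t^{2-n}dt .$$
For $\phi\in C_c^\infty(B)$ and a family $A=(A_\rho)$ of operators on $\mathcal H$, define
$$\mathcal F_\phi(A)=\frac{\mathbb E\operatorname{Tr}\big(A_\rho\,\mathcal T(-\Delta\phi)\big)}{(2\pi)^n\beta_0N}.$$

**Theorem 3.** *Let $q=\Delta\ell+|\nabla\ell|^2$. For every $\phi\in C_c^\infty(B)$,*
$$\lim_{M\to\infty}\limsup_{T\to\infty}\big|\mathcal F_\phi(S^{[M]})-\langle q,\phi\rangle\big|=0 .$$

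In particular, $\langle q,\phi\rangle=\lim_M\limsup_T\operatorname{Re}\mathcal F_\phi(S^{[M]})$ for real $\phi$.

### Step 4. Recover $\gamma$ from $q$

For real $v\in1+C_c^\infty(B)$ we now know
$$\mathcal I(v)=\int_B|\nabla v|^2+\langle q,v^2\rangle=\int_B\gamma|\nabla(e^{-\ell}v)|^2 .$$
Taking $v=e^{\ell_\lambda}$ with $\lambda\to\infty$ shows that $\inf\mathcal I=0$. Poincaré's inequality for $e^{-\ell}v-1$ gives $\|v-\sqrt\gamma\|_{L^2(B)}^2\le C\mathcal I(v)$.

Choose increasing finite-dimensional spaces $X_i\subset C_c^\infty(B)$ whose union is dense in the $C^1$ norm. Minimizing $\mathcal I$ over $1+X_i$ amounts to a positive definite linear system, and the minimizers converge to $\sqrt\gamma$ in $L^2(B)$.

Thus Theorem 1 follows from Theorem 3.

## 3. Estimates for the free operator

If $|m(\xi)|\le\tau y$, then $|\xi\cdot\omega|\le y$, and the component of $\xi$ orthogonal to $\omega$ has length within $2y$ of $\tau$. This set meets any ball of radius $r$ in measure at most $Cy^2r^{n-2}$. Summing dyadically, for all $r,\tau>0$ and $0<y\le\infty$,
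$$\int_{B(\xi,r)\cap\{|m|\le\tau y\}}|m|^{-1}\le C\tau^{-1}r^{n-2}\min(r,y).\tag{3.1}$$

Write $\rho=\tau Oe_1$, with $O$ Haar distributed in $O(n)$. Fix $\xi_0\in\mathbb R^n$ and $k\ne0$, and put $\xi=\tau O\xi_0$. Then
$$m_\rho(\xi+k)=\tau^2m_{e_1}(\xi_0+O^{-1}k/\tau).$$
The vector $O^{-1}k/\tau$ lies in the ball of radius $r=|k|/T$ and has density at most $Cr^{-n}$. So (3.1) gives, uniformly in $\xi_0$ and $0<\theta\le\infty$,
$$\mathbb E\,\frac{1_{\{|m(\xi+k)|\le\theta\tau^2\}}}{|m(\xi+k)|}\le\frac C{|k|^2}\min\Big(\frac{|k|}T,\theta\Big).\tag{3.2}$$
If $\xi\in\Sigma$ and $|k|\ge8T$, then $|m(\xi+k)|\ge|k|^2/2$. Hence, when $\xi$ is uniformly distributed on $\Sigma$,
$$\mathbb E\,|m(\xi+k)|^{-1}\le C|k|^{-2}\min(|k|/T,1).\tag{3.3}$$

Fix a real $\chi\in C_c^\infty(\mathbb R^n)$ equal to $1$ near $\overline B$. With a constant $C_0\ge5$ to be chosen in Section 5, set
$$G_1=(P+C_0T^2)^{-1},\qquad G_0=G-G_1,\qquad\mathcal Dv=(v,\nabla v/T),$$
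$$J=(T^2-\Delta)^{-1/2},\qquad w=(|m|+T)(1+|\xi|^2/T^2),\qquad Z=w(D)^{-1/2}.$$
The symbol of $\mathcal DZ$ has length $(|m|+T)^{-1/2}$. Since $|m+C_0T^2|\ge T^2+|\xi|^2$, we also have
$$\|\mathcal DJ\|+\|Z^{-1}G_1\|\le C/T.\tag{3.4}$$

The next lemma is a variant of [12, Lemma 2.2].

**Lemma 3.1.** *We have $\|\chi\mathcal DE\|\le C$, and $\chi G_0\chi=ZUZ$ with $\|U\|_{L^2\to L^2}\le C$.*

*Proof.* Since $T+|\xi|\le C(|m(\xi)|+T)$, we have $w(\eta)\le C\langle\xi-\eta\rangle^4w(\xi)$. The rapid decay of $\hat\chi$ and Cauchy–Schwarz then give
$$|\widehat{\chi u}|^2+w^{-1}|\widehat{\chi Z^{-1}u}|^2\le C\langle\cdot\rangle^{-n-1}*|\hat u|^2 .$$
The integral of the right side against a measure with bounded mass on unit balls is at most $C\|u\|_2^2$. The measure $\nu$ has this property, which bounds $E^*\chi$ and hence $\chi\mathcal DE$. By (3.1), so does $(1+T/|m|)\,d\xi$. The symbol of $G_0$ is bounded by $C(1+T/|m|)/w$, so Cauchy–Schwarz bounds $U=Z^{-1}\chi G_0\chi Z^{-1}$. ∎

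Given $\rho$, let $\xi,\eta$ be independent and uniform on $\Sigma$, and put $k=\eta-\xi$. Their angle $\vartheta$ has density $|\mathbb S^{n-3}||\mathbb S^{n-2}|^{-1}\sin^{n-3}\vartheta$, and $|k|=2\tau\sin(\vartheta/2)$. After averaging in $\omega$, the direction of $k$ is uniform. So $(t,k)$ has joint density
$$\frac{c_n\psi(t)t^{2-n}}{N|k|^2}\Big(1-\frac{|k|^2}{4\tau^2}\Big)^{(n-4)/2}1_{\{|k|<2\tau\}}.\tag{3.5}$$
Integrating in $t$, the density of $k$ has the form $\beta(|k|/T)/(N|k|^2)$. The function $\beta$ is bounded, also when $n=3$, and $|\beta(y)-\beta_0|\le Cy$.

Fix $s=10n$, and define
$$\|A\|_{(N)}=\inf\{\|A'\|+N^{-1}\|A''\|_{tr}:A=A'+A''\}.$$

**Lemma 3.2.** *For functions $u$ and vector fields $F$ supported in $B$,*
$$\|\mathcal T(u)\|\le C\|u\|_\infty,\qquad\|\mathcal T(u)\|_{tr}\le N\|u\|_1,\qquad\mathbb E\|\mathcal T(\nabla\cdot F)\|_{HS}^2\le CN\|F\|_2^2.\tag{3.6}$$
*Consequently,*
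$$\mathbb E\|\mathcal T(\nabla\cdot F+u)\|_{(N)}\le C(\|F\|_2+\|u\|_1),\qquad|\mathcal F_\phi(A)|\le C\|\phi\|_{C^2}\,\mathbb E\|A\|_{(N)}.\tag{3.7}$$
*If $u$ is a compactly supported distribution with $|\hat u(k)|\le\langle k\rangle$, then*
$$|\mathcal F_\phi(\mathcal T(u))-\langle u,\phi\rangle|\le CT^{-1}\|\phi\|_{C^s}.\tag{3.8}$$

*Proof.* The first bound follows from Lemma 3.1. The second follows from $\||u|^{1/2}E\|_{HS}^2=N\|u\|_1$. The third follows from
$$\mathbb E\|\mathcal T(\nabla\cdot F)\|_{HS}^2=N\int\beta(|k|/T)\,|k|^{-2}|k\cdot\hat F|^2dk .$$
Cutting the singular values of $A$ at height $\lambda$ gives
$$A=A'+A'',\qquad\|A'\|\le\lambda,\qquad\|A''\|_{tr}\le\|A\|_{HS}^2/\lambda.\tag{3.9}$$
Thus $\|A\|_{(N)}\le2N^{-1/2}\|A\|_{HS}$, and (3.7) follows from (3.6). Finally,
$$\mathcal F_\phi(\mathcal T(u))=(2\pi)^{-n}\beta_0^{-1}\int\beta(|k|/T)\,\hat u(k)\hat\phi(-k)\,dk,$$
which gives (3.8). ∎

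## 4. A partial Liouville transform

Put
$$f=\nabla\ell_T,\qquad d=\ell-\ell_T,\qquad h=|f|+T|d|+T^{-1}|\nabla\cdot f| .$$
These functions are supported in $B_2$. Let $g$ be the Hardy–Littlewood maximal function of $|\nabla\ell|$, so that $\|g\|_2\le C$. Using $|d|\le T^{-1}\int_0^1|\nabla\ell|_{T/t}\,dt$ and the boundedness of $\ell$, we get
$$h\le C\min(T,g),\qquad|\nabla d|\le Cg\qquad\text{a.e.}\tag{4.1}$$

Write $\nabla_\pm=\nabla\pm\rho$. For $v,v'\in H^1(B)$, put $u=e^{\rho\cdot x-\ell_T}v$ and $u'=e^{-\rho\cdot x-\ell_T}v'$. Then
$$\int_B\gamma\nabla u\cdot\nabla u'=\int_Be^{2d}(\nabla_+-f)v\cdot(\nabla_--f)v'=\int_B\nabla_+v\cdot\nabla_-v'+\langle Vv,v'\rangle,\tag{4.2}$$
where
$$\langle Vv,v'\rangle=\int(e^{2d}-1)\nabla_+v\cdot\nabla_-v'-e^{2d}f\cdot\nabla(vv')+e^{2d}|f|^2vv' .$$
Thus $\nabla\cdot\gamma\nabla u=0$ is equivalent to $(P+V)v=0$. The part of $V$ that is linear in $\ell$ is
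$$\langle Lv,v'\rangle=\int2d\,\nabla_+v\cdot\nabla_-v'+(\nabla\cdot f)vv' .$$
Each of $V$, $L$ and $V-L$ has the form $\mathcal D^*\mathbf c\,\mathcal D$, where $\mathbf c$ is a matrix function satisfying
$$|\mathbf c|\le CTh\quad\text{for }V\text{ and }L,\qquad|\mathbf c|\le Ch^2\quad\text{for }V-L.\tag{4.3}$$
Replacing $\rho$ by $-\rho$ replaces $P,G,V,L,\Gamma$ by their adjoints. It leaves $E$, $Z$, $J$ and the law of $\rho$ unchanged.

**Lemma 4.1.** *The operator $\mathcal K-I$ is compact. Restriction to $\partial B$ is a bijection from the solutions $v\in H^1(B)$ of*
$$v+GVv=Ea\quad\text{in }B\tag{4.4}$$
*onto the solutions of (2.3). These solutions satisfy $E^*\Gamma v=E^*Vv$.*

*Proof.* Every element of $H^{1/2}(\partial B)$ is the trace of a unique solution $v$ of $(P+V)v=0$ in $B$. If $e^{-\rho\cdot x}v'$ is harmonic in $B$, then (4.2) gives $\langle\Gamma v,v'\rangle=\langle Vv,v'\rangle$. Taking $v'=e^{-i\eta\cdot x}$ with $\eta\in\Sigma$ gives $E^*\Gamma v=E^*Vv$. Taking $v'=G_{-\rho}y$ with $y\in H^{-1/2}(\partial B)$ gives $G\Gamma v=GVv$ on $\partial B$.

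Compactness follows because $e^{\rho\cdot x}GVv$ is harmonic near $\partial B$. Also $P(v+GVv-Ea)=0$ in $B$, so this function vanishes exactly when its trace does. Finally, every solution of (4.4) satisfies $(P+V)v=0$. ∎

We next compute the first two Born terms. For $v=e^{i\xi\cdot x}$, $v'=e^{-i\eta\cdot x}$ and $k=\eta-\xi$,
$$2\nabla_+v\cdot\nabla_-v'=\big(m(\xi)+m(\eta)-|k|^2\big)e^{-ik\cdot x}.$$
Since $\frac12\nabla e^{2d}+e^{2d}f=e^{2d}\nabla\ell$, it follows that
$$E^*VE=\mathcal T(\tilde q),\qquad\tilde q=\nabla\cdot(e^{2d}\nabla\ell)+e^{2d}|f|^2.\tag{4.5}$$
It also follows that, for all $\xi,\eta\in\mathbb R^n$,
$$\langle Le^{i\xi\cdot x},e^{-i\eta\cdot x}\rangle=-|k|^2\hat\ell(k)+\big(m(\xi)+m(\eta)\big)\hat d(k).\tag{4.6}$$
Because $PE=0$, we have
$$LE=(\nabla\cdot f-2\nabla d\cdot\nabla_+)E=T\,\mathbf c\,\mathcal DE,\qquad\text{with }|\mathbf c|\le Cg1_{B_2}.\tag{4.7}$$
Define
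$$Y_\rho=|m(D)|^{-1/2}LE,\qquad Q=E^*LGLE=Y_{-\rho}^*\,\tfrac{|m|}{m}(D)\,Y_\rho,$$
$$e_T(\ell)^2=\int\min\Big(\frac{|k|}T,\frac T{|k|}\Big)|k|^2|\hat\ell(k)|^2dk .$$
Note that $e_T(\ell)\le C$, and that $e_T(\ell)\to0$ as $T\to\infty$ for fixed $\ell$. Let $\Pi_\theta$ be the Fourier projection onto $\{|m|\le\theta\tau^2\}$.

**Lemma 4.2.** *For $0<\theta\le1$,*
$$\mathbb E\|Y\|_{HS}^2+\mathbb E\|Q\|_{tr}\le CNe_T(\ell)^2,\qquad\mathbb E\|\Pi_\theta Y\|_{HS}^2+\mathbb E\|\Pi_\theta ZLZ\Pi_\theta\|_{HS}^2\le C\theta N .$$

*Proof.* By (4.7), for $\xi\in\Sigma$ the Fourier transform of $Le^{i\xi\cdot x}$ at $\xi+k$ is bounded by $C|k|\min(|k|,T)|\hat\ell(k)|$. So (3.3) and (3.2) give the bounds for $Y$ and $\Pi_\theta Y$. The bound for $Q$ follows from its factorization.

Since $\Phi$ is even, $T^2|\hat d(k)|\le C|k|^2|\hat\ell(k)|$. If $|m(\xi)|,|m(\eta)|\le\theta\tau^2$, then $|k|\le6T$ and (4.6) is bounded by $C|k|^2|\hat\ell(k)|$. Hence
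$$\|\Pi_\theta ZLZ\Pi_\theta\|_{HS}^2\le C\int_{|k|\le6T}|k|^4|\hat\ell(k)|^2\int_{|m(\xi)|\le\theta\tau^2}\frac{d\xi}{|m(\xi)|\,|m(\xi+k)|}\,dk .$$
Substitute $\xi=\tau O\xi_0$. By (3.2) and then (3.1), the mean of the inner integral is at most
$$CN|k|^{-2}\int_{|m_{e_1}|\le\theta}|m_{e_1}|^{-1}\,d\xi_0\le C\theta N|k|^{-2}.\qquad∎$$

## 5. The scattering operator modulo small rank

Let $0<\varepsilon\le\varepsilon_0(n,K_0)$, with $\varepsilon_0$ sufficiently small, and assume
$$\varepsilon^{6n}\ge T^{-1/2}+\int_{\{g>T^{1/4}\}}g^2 .\tag{5.1}$$
Since $g\in L^2$, we can take $\varepsilon\to0$ as $T\to\infty$.

For a family of bounded operators between Hilbert spaces, write $A=O_*(y)$ if
$$A_\rho=A'_\rho+F_\rho,\qquad\|A'_\rho\|\le Cy,\qquad\mathbb E\operatorname{rank}F_\rho\le C\varepsilon N .$$
Then $O_*(y)+O_*(y')=O_*(y+y')$ and $O_*(y)O_*(y')=O_*(yy')$. At most $\|A\|_{HS}^2/y^2$ singular values of $A$ exceed $y$, so
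$$\mathbb E\|A\|_{HS}^2\le C\varepsilon y^2N\quad\Longrightarrow\quad A=O_*(y).\tag{5.2}$$

**Lemma 5.1.**

(a) *$JVE$, $JLE$, $ZLE$ and $Z^{-1}G_1LE$ are $O_*(\varepsilon^{-1/2})$.*

(b) *$JVZ$, $Z(V-L)E$ and $J(V-L)E$ are $O_*(\varepsilon^4)$.*

(c) *$ZVZ=O_*(\varepsilon^2)$.*

Taking adjoints and changing the sign of $\rho$ gives the same bounds for $E^*VJ$, $E^*LZ$, $ZVJ$, and so on.

*Proof.* We first show that
$$h\mathcal DE=O_*(\varepsilon^{-1/2}),\qquad h\mathcal DZ=O_*(\varepsilon^5).\tag{5.3}$$
For any function $u$ we have $\|u\mathcal DE\|_{HS}^2\le5N\|u\|_2^2$. With (5.2), this gives the first claim.

For the second, let $h'=h1_{\{g>T^{1/4}\}}$ and $r=\varepsilon^{-5}T$. By (4.1) and (5.1),
$$\|(h-h')\mathcal DZ\|\le CT^{-1/4}\le C\varepsilon^5,\qquad\|h'\mathcal DZ1_{\{|D|>r\}}\|\le CT/r=C\varepsilon^5 .$$
Using (3.1) on $|\xi|\le4T$, and $|m|\ge|\xi|^2/2$ elsewhere,
$$\|h'\mathcal DZ1_{\{|D|\le r\}}\|_{HS}^2\le C\|h'\|_2^2\int_{|\xi|\le r}|m|^{-1}\le C\varepsilon^{6n}r^{n-2}\le C\varepsilon^{11}N .$$
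Now (5.2) proves (5.3).

For (a), the first two bounds follow from (3.4), (4.3) and (5.3). The third follows from Lemma 4.2, since $w\ge|m|$. The fourth follows from (3.4) and $\|LE\|_{HS}^2\le CT^2N$, which is a consequence of (4.7).

The first two bounds in (b) also follow from (3.4), (4.3) and (5.3). For the third,
$$\|J(V-L)E\|_{HS}^2\le CNT^{-2}\int h^4\le C\varepsilon^{6n}N .$$

For (c), (4.3) and (5.3) give $Z(V-L)Z=O_*(\varepsilon^{10})$. Take $\theta=\varepsilon^6$, so that $\|\mathcal DZ(I-\Pi_\theta)\|\le\varepsilon^{-3}/T$. By (4.3) and (5.3), both $(I-\Pi_\theta)ZLZ$ and $\Pi_\theta ZLZ(I-\Pi_\theta)$ are $O_*(\varepsilon^2)$. So is $\Pi_\theta ZLZ\Pi_\theta$, by Lemma 4.2 and (5.2). ∎

Put $\mathcal B=\mathcal T(\tilde q)-Q$. Note that $\mathcal B_{-\rho}=\mathcal B_\rho^*$.

**Proposition 5.2.** *We have $S=\mathcal B+O_*(\varepsilon)$. Moreover, there are operators $\tilde S=\mathcal B+O_*(\varepsilon)$ and closed subspaces $\mathcal H'\subset\mathcal H$, with $\mathbb E\operatorname{codim}\mathcal H'\le C\varepsilon N$, such that for each $a\in\mathcal H'$ equation (4.4) has a solution satisfying*
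$$E^*Vv=\tilde Sa,\qquad\|v\|_{H^1(B)}\le CT^C\|a\| .$$

*Proof.* **Elliptic inversion.** The form of $P+V$ is the middle expression in (4.2), integrated over $\mathbb R^n$. Here $e^{2d}\asymp1$ and $|\rho|+|f|\le CT$. For $C_0=C_0(n,K_0)$ large, we therefore have
$$\operatorname{Re}\big((P+V+C_0T^2)v,v\big)\ge C^{-1}\|J^{-1}v\|_2^2,\qquad v\in H^1(\mathbb R^n).$$
By the Lax–Milgram lemma, $R=(P+V+C_0T^2)^{-1}$ exists and $R=JR'J$ with $\|R'\|\le C$. The resolvent identities give $R=G_1-RVG_1$ and $(I+VG_1)^{-1}=I-VR$ on $H^{-1}$.

Set $W=V-VRV$, so that $W=\chi W\chi$. Lemma 5.1 gives
$$ZWZ=O_*(\varepsilon^2),\qquad ZWE=ZLE+O_*(\varepsilon^3),\qquad E^*WZ=E^*LZ+O_*(\varepsilon^3).\tag{5.4}$$
It also gives $E^*VRVE=E^*LRLE+O_*(\varepsilon^3)$ and
$$E^*L(G_1-R)LE=(E^*LJ)\,R'\,(JVZ)\,(Z^{-1}G_1LE)=O_*(\varepsilon^3).$$
Therefore
$$E^*WE=\mathcal T(\tilde q)-E^*LG_1LE+O_*(\varepsilon^3).\tag{5.5}$$

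**Reformulation of (4.4).** Under the correspondence $y=Vv$, $v=Ea-Gy$, equation (4.4) is equivalent to $y+VGy=VEa$ for $y\in H^{-1}$ supported in $B_2$. Applying $I-VR$, this becomes
$$y=W(Ea-G_0y)=W(Ea-ZUZy).$$
With $z=Zy\in L^2$, it is equivalent to
$$(I+ZWZU)z=ZWEa.\tag{5.6}$$
Indeed, if $z$ solves (5.6), then $y=W(Ea-ZUz)$ has the required support and satisfies $Zy=z$.

**Solution off a small subspace.** By (5.4), $ZWZU=A'+F$ with $\|A'\|\le C\varepsilon^2\le1/2$ and $\mathbb E\operatorname{rank}F\le C\varepsilon N$. Put
$$z(a)=(I+A')^{-1}ZWEa,\qquad\mathcal H'=\{a:Fz(a)=0\}.$$
Then $\operatorname{codim}\mathcal H'\le\operatorname{rank}F$. For $a\in\mathcal H'$, the function $z(a)$ solves (5.6). The corresponding $v$ satisfies $E^*Vv=E^*y=\tilde Sa$, where
$$\tilde S=E^*WE-(E^*WZ)\,U(I+A')^{-1}\,(ZWE).$$
By (5.4) and Lemma 5.1(a), the subtracted term equals
$$E^*LZUZLE+O_*(\varepsilon)=E^*LG_0LE+O_*(\varepsilon).$$
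Together with (5.5), this gives $\tilde S=\mathcal B+O_*(\varepsilon)$.

The bound on $v$ holds because $\chi E:\mathcal H\to H^1$, $W:H^1\to H^{-1}$, $Z:H^{-1}\to L^2$, $Z:L^2\to H^1$ and $\chi G\chi:H^{-1}\to H^1$ all have norms polynomial in $T$.

**Comparison with $S$.** The operator $F$ is injective on $\ker(I+A'+F)$. By Lemma 4.1 and the equivalences above, $\dim\ker\mathcal K\le\operatorname{rank}F$. For $a\in\mathcal H'$, both $v|_{\partial B}$ and $\mathcal K^\dagger(Ea|_{\partial B})$ solve (2.3). Hence $(S-\tilde S)\mathcal H'\subset E^*\Gamma\ker\mathcal K$, and $\operatorname{rank}(S-\tilde S)\le2\operatorname{rank}F$. ∎

## 6. Proof of Theorems 3 and 1

**Lemma 6.1.** *Let $S$ be compact, and suppose $S=A+X+F$ with $\|A\|\le M/2$ and $\operatorname{rank}F=r$. Then*
$$\|S^{[M]}-A\|_{(N)}\le C\big(\|X\|_{(N)}+Mr/N\big).$$

*Proof.* Take any splitting $X=X'+X''$. We always have $\|S^{[M]}-A\|\le2M$, which suffices if $\|X'\|>M/4$.

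Otherwise $S$ has at most $r+4\|X''\|_{tr}/M$ singular values above $M$. Hence $S^{[M]}-A=X+F'$ with $\operatorname{rank}F'\le2r+4\|X''\|_{tr}/M$. If $\Pi$ is the orthogonal projection onto the range of $F'$, then
$$S^{[M]}-A=(I-\Pi)X+\Pi(S^{[M]}-A).$$
The last term has trace norm at most $2M\operatorname{rank}F'$. Take the infimum over splittings. ∎

*Proof of Theorem 3.* Given $\delta>0$, choose $q'=\nabla\cdot F'+u'$, with $F',u'$ smooth and compactly supported in $B$, such that
$$\|F'-\nabla\ell\|_2+\big\|u'-|\nabla\ell|^2\big\|_1\le\delta .$$
By (3.6), there is $M_\delta$ with $\|\mathcal T(q')\|\le M_\delta/2$ for all $T$ and $\rho$.

As $T\to\infty$, the function $d$ stays bounded and tends to $0$ in $L^2$, and $f\to\nabla\ell$ in $L^2$. Hence $e^{2d}\nabla\ell\to\nabla\ell$ in $L^2$ and $e^{2d}|f|^2\to|\nabla\ell|^2$ in $L^1$. For $M\ge M_\delta$, Proposition 5.2, Lemmas 6.1 and 4.2, and (3.7) give
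$$\mathbb E\|S^{[M]}-\mathcal T(q')\|_{(N)}\le C\big(\delta+o(1)+e_T(\ell)^2+\varepsilon+M\varepsilon\big).$$
Let $T\to\infty$ with $\varepsilon\to0$. By (3.7) and (3.8),
$$\limsup_{T\to\infty}\big|\mathcal F_\phi(S^{[M]})-\langle q,\phi\rangle\big|\le C\delta\|\phi\|_{C^2}\qquad\text{for all }M\ge M_\delta .$$
This proves Theorem 3, and with it Theorem 1. ∎

## 7. The averaged second Born term

The bound (3.7) costs two derivatives of $\phi$. For $Q$, cancellation in the average removes this cost from the leading term.

**Proposition 7.1.** *For $\phi\in C_c^\infty(B)$,*
$$|\mathcal F_\phi(Q)|\le C\|\phi\|_\infty\log T+CT^{-1/4}\|\phi\|_{C^s}.$$

*Proof.* Call a term *negligible* if it is $O(T^{-1/4}\|\phi\|_{C^s})$. We use $|\hat\phi(k)|\le C\langle k\rangle^{-s}\|\phi\|_{C^s}$ throughout.

**1. The kernel.** Put $b=\widehat{\Delta\ell}$. For $\xi,\eta\in\Sigma$ and $k=\eta-\xi$, we have $m(\xi+\kappa)+m(\eta-\kappa)=-2\kappa\cdot(k-\kappa)$. Insert (4.6) into $Q$, and symmetrize the term quadratic in $d$ under $\kappa\mapsto k-\kappa$. This gives
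$$Q=Q^0+\mathcal T\big(2d\Delta\ell+|\nabla d|^2\big),\qquad Q^0(\eta,\xi)=(2\pi)^{-n}\int\frac{b(\eta-y)\,b(y-\xi)}{m(y)}\,dy .$$
Here $d\Delta\ell=\nabla\cdot(d\nabla\ell)-\nabla d\cdot\nabla\ell$, and $\|d\|_2\le C/T$. By (3.8), the second term contributes $O(\|\phi\|_\infty)$ plus a negligible term. It remains to bound
$$\mathcal F_\phi(Q^0)=\frac N{(2\pi)^n\beta_0}\,\mathbb E\big[Q^0(\eta,\xi)\,|k|^2\hat\phi(-k)\big],$$
with $\xi,\eta$ random as in (3.5). Cauchy–Schwarz and (3.3) give $\mathbb E|Q^0(\eta,\xi)|\le C$. So the region $|k|>T$ is negligible.

Let $b^\sharp=\langle\cdot\rangle^{-n-2}*|b|$, an even function. Since $b=(2\pi)^{-n}\hat\chi*b$ and $b/\langle\cdot\rangle\in L^2$,
$$|b(\kappa+y)|+|\nabla b(\kappa+y)|\le C\langle y\rangle^{n+2}b^\sharp(\kappa),\qquad\int\frac{b^\sharp(\kappa)^2}{|\kappa|^2}\,d\kappa\le C.\tag{7.1}$$
For the integral, note that $b^\sharp/\langle\cdot\rangle\in L^2\cap L^\infty$ and $n\ge3$.

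**2. Averaging at fixed $k$.** Let $|k|\le T$ and $\omega'=(\xi+\eta)/|\xi+\eta|$. Given $(t,k)$, rotation invariance shows that $(\omega,\omega')$ is a uniformly distributed orthonormal pair in $k^\perp$. The vector $z=\tau\omega'-(\xi+\eta)/2$ satisfies $|z|\le|k|^2/T$, and
$$Q^0(\eta,\xi)=(2\pi)^{-n}\int\frac{b(k/2-\kappa-z)\,b(k/2+\kappa+z)}{m(\tau\omega'+\kappa)}\,d\kappa .$$
Let $\mathbb E_k$ denote the average over this pair and over an independent $t$ with density proportional to $\psi(t)t^{2-n}$. Let $\kappa^\parallel$ be the projection of $\kappa$ onto the plane spanned by $\omega,\omega'$. Given this plane,
$$m(\tau\omega'+\kappa)=|\kappa|^2+2T|\kappa^\parallel|\,te^{i\vartheta},$$
with $\vartheta$ uniform. The variable $te^{i\vartheta}$ has a bounded density in the disc of radius $2$. Treating separately the cases $8T|\kappa^\parallel|\le|\kappa|^2$ and $8T|\kappa^\parallel|>|\kappa|^2$, we get
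$$\mathbb E_k|m(\tau\omega'+\kappa)|^{-1}\le C|\kappa|^{-2}.\tag{7.2}$$
For $r\ge0$, the mean of $(1+re^{i\vartheta})^{-1}$ is $1$ if $r<1$ and $0$ if $r>1$. Hence
$$\mathbb E_k\,m(\tau\omega'+\kappa)^{-1}=\frac{\mu(\kappa,k)}{|\kappa|^2},\qquad\mu(\kappa,k)=\mathbb E_k\,\Theta\Big(\frac{2T|\kappa^\parallel|}{|\kappa|^2}\Big).$$
Here $\Theta(y)$ is the probability that $ty<1$. It is smooth, equals $1$ for $y\le1/2$, and vanishes for $y\ge1$.

By (7.1) and (7.2), replacing $z$ by $0$ makes a negligible error. So does replacing the factor $(1-|k|^2/4\tau^2)^{(n-4)/2}$ in (3.5) by $1$, and then restoring the region $|k|>T$. Up to negligible terms, $\mathcal F_\phi(Q^0)$ therefore equals
$$(2\pi)^{-2n}\iint b(k/2-\kappa)\,b(k/2+\kappa)\,\frac{\mu(\kappa,k)}{|\kappa|^2}\,\hat\phi(-k)\,d\kappa\,dk.\tag{7.3}$$

**3. A multiplier bound.** Fix $\kappa\neq0$, and let $k'$ be the component of $k$ orthogonal to $\kappa$. The projection of $\kappa$ onto $k^\perp$ has length $|\kappa||k'|/|k|$. The length $|\kappa^\parallel|$ is this number times a random factor whose law depends only on $n$. So $\mu(\kappa,\cdot)$ is an average of multipliers $\Theta(r|k'|/|k|)$ with $r\ge0$.

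Multiply such a multiplier by a fixed smooth cutoff to $|k|\asymp1$. For $r\le1$, the product has uniformly bounded support and derivatives. For $r>1$, the same is true after the substitution $k'\mapsto k'/r$. Linear substitutions preserve the $L^1$ norm of the inverse Fourier transform.

Let $\phi^{(i)}$, $i\in\mathbb Z$, be the Littlewood–Paley pieces of $\phi$. By homogeneity,
$$\|\mu(\kappa,D)\phi\|_\infty\le C\sum_i\|\phi^{(i)}\|_\infty\le C\|\phi\|_\infty\log T+CT^{-1}\|\phi\|_{C^1}.\tag{7.4}$$
For $i<0$ we used $\|\phi^{(i)}\|_\infty\le C2^{in}\|\phi\|_1$.

**4. Removing small $\kappa$.** The number $\mu(\kappa,k)$ is at most the probability that $|\omega\cdot\kappa|<|\kappa|^2/(2T)$. So its mean over the directions of $k$ is at most $C|\kappa|/T$. By (7.1), the region $|\kappa|\le T^{3/4}$ in (7.3) is negligible, even with absolute values inside the integral. We may thus replace $\mu/|\kappa|^2$ by
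$$\tilde\mu(\kappa,k)=\big(1-\Theta(T^{-3/4}|\kappa|)\big)\,\mu(\kappa,k)\,|\kappa|^{-2}.$$
This vanishes for $|\kappa|\le T^{3/4}/2$. Since $|\nabla_\kappa\mu|\le CT|\kappa|^{-2}$, we have $|\nabla_\kappa\tilde\mu|\le CT^{-1/2}|\kappa|^{-2}$.

**5. Freezing $\kappa$.** Take a real $\zeta_0\in C_c^\infty(B_1)$ with $\|\zeta_0\|_2=1$, and put $\zeta=T^{-n/8}\zeta_0(T^{-1/4}\,\cdot)$. Then
$$\int\tilde\mu(y,k)\,\zeta(\kappa+k/2-y)\,\zeta(\kappa-k/2-y)\,dy=\tilde\mu(\kappa,k)+O\big(T^{-1/4}\langle k\rangle|\kappa|^{-2}\big),$$
because $|y-\kappa|\le T^{1/4}$ on the support of the integrand. By (7.1), this error is negligible in (7.3).

Define $u^y$ by $\widehat{u^y}=\zeta(\cdot-y)\,b$. Recall that $b(-\kappa)=\overline{b(\kappa)}$ and that $\tilde\mu$ is even in $k$. By Plancherel's theorem, (7.3) equals, up to negligible terms,
$$\iint|u^y(x)|^2\,\big(\tilde\mu(y,D)\phi\big)(x)\,dx\,dy .$$
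Finally,
$$\int_{|y|\ge T^{3/4}/2}|y|^{-2}\|u^y\|_2^2\,dy\le C\|\nabla\ell\|_2^2 .$$
Now (7.4) completes the proof. ∎

## 8. Proof of Theorem 2

The Hölder estimate follows from the $L^2$ estimate by Morrey's embedding and interpolation. For the $L^2$ estimate we may assume that $2<p\le4$ and that $\delta$ is small. In this section $C$ depends on $\Omega,p,K$, while $c>0$ depends only on $n,p$. Both may change from line to line.

### 8.1. Extension

Extend $\ell_j=\frac12\log\gamma_j$ to functions supported in $B_1$ and bounded in $W^{1,p}\cap L^\infty$. By Lemma 2.1, $|\ell_1-\ell_2|\le C\delta$ on $\partial\Omega$. Outside $\Omega$, replace $\ell_2$ by
$$\ell_1+\max\big(-C\delta,\min(C\delta,\ell_2-\ell_1)\big).$$
This does not change its trace, so $\ell_2$ remains bounded in $W^{1,p}\cap L^\infty$. Now $|\gamma_1-\gamma_2|\le C\delta$ outside $\Omega$. Inserting the solution for one conductivity into (2.2) for the other gives
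$$\|\Lambda^B_{\gamma_1}-\Lambda^B_{\gamma_2}\|\le C\delta=:e^{-13T_1}.$$
It suffices to prove that $\|\ell_1-\ell_2\|_2\le CT_1^{-c}$.

We attach an index $j$ to the objects built from $\ell_j$. The maximal theorem gives
$$\int_{\{g_j>\lambda\}}g_j^2\le C\lambda^{2-p}.\tag{8.1}$$
So for large $T$, condition (5.1) holds for both conductivities with $\varepsilon=T^{-(p-2)/(30n)}$.

### 8.2. Comparison of the Born terms

**Lemma 8.1.** *For $C\le T\le T_1$, we have $\mathbb E\|\mathcal B_1-\mathcal B_2\|_{(N)}\le CT^{-c}$.*

*Proof.* Apply Proposition 5.2 to $(\gamma_1,\rho)$ and to $(\gamma_2,-\rho)$. Take $a_1,a_2$ in the respective subspaces, with solutions $v_1,v_2$. By Lemma 4.1,
$$Ea_1=v_1+G\Gamma_1v_1,\qquad Ea_2=v_2+G^*\Gamma_2^*v_2\qquad\text{on }\partial B .$$
Therefore
$$\big((\tilde S_{1,\rho}-\tilde S_{2,-\rho}^*)a_1,a_2\big)=(\Gamma_1v_1,Ea_2)-(Ea_1,\Gamma_2^*v_2)=\big((\Gamma_1-\Gamma_2)v_1,v_2\big).$$
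This is bounded by $CT^Ce^{12T-13T_1}\|a_1\|\|a_2\|\le C\varepsilon\|a_1\|\|a_2\|$. Both subspaces have mean codimension at most $C\varepsilon N$, so
$$\mathcal B_1-\mathcal B_2=O_*(\varepsilon).\tag{8.2}$$

To control the finite rank part, we claim that for $\lambda\ge1$,
$$\mathcal B_j=\mathcal B_j'+\mathcal B_j'',\qquad\|\mathcal B_j'\|\le C\lambda^3,\qquad\mathbb E\|\mathcal B_j''\|_{tr}\le C\lambda^{-c}N.\tag{8.3}$$
For the divergence term in $\tilde q$, use (3.6) and (3.9). For the term $e^{2d}|f|^2$, split into $\{g\le\lambda\}$ and $\{g>\lambda\}$, and use (3.6) and (8.1).

For $Q$, put $\theta=\lambda^{1-p/2}\ge\lambda^{-1}$ and, with $\mathbf c$ as in (4.7),
$$Y'=(I-\Pi_\theta)\,|m(D)|^{-1/2}\,T\mathbf c\,1_{\{g\le\lambda\}}\mathcal DE .$$
By Lemma 3.1, $\|Y'\|\le C\theta^{-1/2}\lambda\le C\lambda^{3/2}$. By Lemma 4.2 and (8.1),
$$\mathbb E\|Y-Y'\|_{HS}^2\le C(\theta+\theta^{-1}\lambda^{2-p})N\le C\theta N .$$
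Replacing both factors $Y$ in $Q$ by $Y'$ gives an operator of norm at most $C\lambda^3$. The error has mean trace norm at most $C\theta^{1/2}N$. This proves (8.3).

Let $\Pi$ be the orthogonal projection onto the range of the finite rank part in (8.2). Then $\|(I-\Pi)(\mathcal B_1-\mathcal B_2)\|\le C\varepsilon$, and (8.3) gives
$$\mathbb E\|\Pi(\mathcal B_1-\mathcal B_2)\|_{tr}\le C(\lambda^3\varepsilon+\lambda^{-c})N .$$
Take $\lambda=\varepsilon^{-1/4}$. ∎

Put $u=\ell_1-\ell_2$ and
$$q^T=\Delta u_T+|f_1|^2-|f_2|^2 .$$
We have $\|d_j\|_2\le C/T$. By (4.1) and (8.1), we also have $\int|d_j||f_j|^2\le CT^{-c}$. So (4.5) gives
$$|\langle\tilde q_1-\tilde q_2-q^T,\phi\rangle|\le CT^{-c}\|\phi\|_{C^2}.$$
Combining this with Lemma 8.1, (3.7) and (3.8), we obtain
$$\big|\langle q^T,\phi\rangle-\mathcal F_\phi(Q_1-Q_2)\big|\le CT^{-c}\|\phi\|_{C^s},\qquad C\le T\le T_1.\tag{8.4}$$
We use (8.4) at two different scales.

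### 8.3. First scale: a gain of regularity

Take $T=T_1$ in (8.4) and apply Proposition 7.1. Since $\|f_j\|_2\le C$, there is $c_1=c_1(n,p)\in(0,1)$ such that
$$|\langle\Delta u,\phi\rangle|\le C\|\phi\|_\infty\log T_1+CT_1^{-c_1}\|\phi\|_{C^s}.$$
Let $\lambda=T_1^{c_1/s}$ and $\phi=(\operatorname{sgn}\Delta u_\lambda)_\lambda$. This gives $\|\Delta u_\lambda\|_1\le C\log T_1$.

The Littlewood–Paley piece of $\nabla u_\lambda$ at frequency $2^i$ is thus $O(2^{-i}\log T_1)$ in $L^1$ and $O(1)$ in $L^p$. By Hölder's inequality it is $O(2^{-i\alpha_0}\log T_1)$ in $L^2$, where $\alpha_0=(p-2)/(2p-2)$. Since $\hat\Phi\ge1/2$ on $B_1$, we conclude that
$$\int_{|k|\le\lambda}|k|^{2+\alpha_0}|\hat u|^2\,dk\le C\log^2T_1.\tag{8.5}$$

### 8.4. Second scale: conclusion

Now take $T=\lambda^{1/2}$. Split frequencies at $|k|=T^2$. Below this level use (8.5). Above it use $\|\nabla u\|_2\le C$ and $|\hat\Phi(k/T)|\le CT/|k|$. We get
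$$e_T(u)\le CT^{-c},\qquad\|u_T\|_{H^{1+\alpha_0/2}}\le C\log T.\tag{8.6}$$
The operator $Y$ is linear in $\ell$. Lemma 4.2 and the factorization of $Q$ therefore give $\mathbb E\|Q_1-Q_2\|_{tr}\le CNe_T(u)$. So (8.4) becomes
$$|\langle q^T,\phi\rangle|\le CT^{-c_2}\|\phi\|_{C^s}\tag{8.7}$$
for some $c_2=c_2(n,p)>0$.

Let $\bar\gamma=\exp\big((\ell_1+\ell_2)_T\big)$, so that $q^T=\bar\gamma^{-1}\nabla\cdot(\bar\gamma\nabla u_T)$. The function $\phi=\bar\gamma u_T$ is supported in $B_2$ and bounded in $H^1\cap L^\infty$. For $r\ge2$,
$$\int\bar\gamma|\nabla u_T|^2=-\langle q^T,\phi_r\rangle-\langle\Delta u_T,\phi-\phi_r\rangle-\int\big(|f_1|^2-|f_2|^2\big)(\phi-\phi_r).$$

- By (8.7), the first term is $O(T^{-c_2}r^s)$.
- In the second term, move the mollifier onto $u_T$. By (8.6), this term is $O(r^{-\alpha_0/2}\log T)$.
- The third term is at most $C\|\phi-\phi_r\|_{p/(p-2)}\le Cr^{-2(p-2)/p}$, by interpolation between $L^2$ and $L^\infty$.

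Choosing $r=T^{c_2/(2s)}$ gives $\|\nabla u_T\|_2\le CT^{-c}$. Poincaré's inequality and $\|u-u_T\|_2\le C/T$ then give $\|\ell_1-\ell_2\|_2\le CT^{-c}$. Since $T$ is a fixed positive power of $T_1\asymp|\log\delta|$, Theorem 2 follows. ∎

## References

1. G. Alessandrini, *Stable determination of conductivity by boundary measurements*, Appl. Anal. 27 (1988), 153–172.
2. G. Alessandrini, *Singular solutions of elliptic equations and the determination of conductivity by boundary measurements*, J. Differential Equations 84 (1990), 252–272.
3. R. M. Brown, *Recovering the conductivity at the boundary from the Dirichlet to Neumann map: a pointwise result*, J. Inverse Ill-Posed Probl. 9 (2001), 567–574.
4. A. P. Calderón, *On an inverse boundary value problem*, Seminar on Numerical Analysis and its Applications to Continuum Physics (1980), 65–73.
5. P. Caro, A. García, J. M. Reyes, *Stability of the Calderón problem for less regular conductivities*, J. Differential Equations 254 (2013), 469–492.
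6. P. Caro, M. Á. García-Ferrero, K. M. Rogers, *Reconstruction for the Calderón problem with Lipschitz conductivities*, Anal. PDE 18 (2025), 2033–2060.
7. P. Caro, K. M. Rogers, *Global uniqueness for the Calderón problem with Lipschitz conductivities*, Forum Math. Pi 4 (2016), e2.
8. L. Chen, Y. Jiang, H. Liu, L. Tao, *Determining $W^{1,n}$ conductivities for Calderón's problem in $\mathbb R^n$*, arXiv:2610.01529.
9. L. C. Evans, R. F. Gariepy, *Measure Theory and Fine Properties of Functions*, CRC Press, 1992.
10. A. García, G. Zhang, *Reconstruction from boundary measurements for less regular conductivities*, Inverse Problems 32 (2016), 115015.
11. B. Haberman, *Uniqueness in Calderón's problem for conductivities with unbounded gradient*, Comm. Math. Phys. 340 (2015), 639–659.
12. B. Haberman, D. Tataru, *Uniqueness in Calderón's problem with Lipschitz conductivities*, Duke Math. J. 162 (2013), 497–516.
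13. N. Mandache, *Exponential instability in an inverse problem for the Schrödinger equation*, Inverse Problems 17 (2001), 1435–1444.
14. A. I. Nachman, *Reconstructions from boundary measurements*, Ann. of Math. 128 (1988), 531–576.
15. R. G. Novikov, *A multidimensional inverse spectral problem for the equation $-\Delta\psi+(v(x)-Eu(x))\psi=0$*, Funct. Anal. Appl. 22 (1988), 263–272.
16. OpenAI, *Nonuniqueness for bounded measurable scalar conductivities in three dimensions*, preprint, September 2026 (as described in [8]).
17. L. Päivärinta, A. Panchenko, G. Uhlmann, *Complex geometrical optics solutions for Lipschitz conductivities*, Rev. Mat. Iberoam. 19 (2003), 57–72.
18. F. Ponce-Vanegas, *Reconstruction of the derivative of the conductivity at the boundary*, Inverse Probl. Imaging 14 (2020).
19. J. Sylvester, G. Uhlmann, *A global uniqueness theorem for an inverse boundary value problem*, Ann. of Math. 125 (1987), 153–169.
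20. A. Tarikere, *Reconstruction of rough conductivities from boundary measurements*, arXiv:2001.05155.
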